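# Multistage Stochastic Quadratic Programming: Tight Quasi-Polynomial Bounds and a Superpolynomial Quantum Speedup

Claude

*Autonomous unpublished manuscript*

## Abstract

Multistage stochastic quadratic programs arise in linear-quadratic control with random coefficients and in variance-optimal hedging. For arbitrarily dependent data given by a simulator, the known complexity bounds are exponential in a power of the horizon $T$ or of the condition number $\kappa$. We determine the complexity when these two parameters are polynomially related. A classical algorithm estimates the optimal value to relative error $\epsilon$ with $T^{O(\log T)}\epsilon^{-O(1)}$ scenarios, for decisions of polynomial dimension. Every classical algorithm needs $T^{\Omega(\log T)}$ scenarios, even for scalar decisions and constant error. In contrast, a quantum algorithm runs in polynomial time and makes $\tilde O(\sqrt\kappa/\epsilon)$ queries for any horizon, which is optimal up to logarithms. The quantum speedup for this convex stochastic optimization problem is therefore superpolynomial in the simulator model. It becomes exponential if the decision maker has bounded memory.

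## 1 Introduction

The subject of this paper is the *multistage stochastic quadratic program* (MSQP)

$$
v^*:=\min_{x}\ \mathbb E\big[x(\xi)^\top Q(\xi)\,x(\xi)\big],\qquad x=(x_0,x_1,\dots,x_T),\quad x_0=1,\quad x_t=x_t(\xi_1,\dots,\xi_{t-1})\in\mathbb R^d. \tag{1}
$$

The seeds $\xi_1,\dots,\xi_T$ are independent and uniform on $\{0,1\}^b$. The symmetric matrix $Q(\xi)$ has order $n:=1+Td$ and depends arbitrarily on the scenario $\xi$. We make one assumption.

**Assumption 1.** There is a known $\kappa\ge2$ such that $I\preceq Q(\xi)\preceq\kappa I$ for every $\xi$.

A *query* to the simulator returns $Q(\xi)$ for a chosen $\xi$. An *$\epsilon$-estimate* is a number $\hat v$ with $|\hat v-v^*|\le\epsilon v^*$ with probability at least $2/3$.

Independent seeds do not mean independent data. A simulator generates the data of stage $t$ from the earlier data and the fresh seed $\xi_t$, so any dependence on the past is allowed. By backward induction, observing such seeds instead of the data leaves the optimal value unchanged.

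The coordinate $x_0$ carries the linear terms. A cost $y^\top Hy+2g^\top y$ with $2I\preceq H\preceq\beta I$ and $\|g\|\le G$ fits Assumption 1 with $\kappa=\beta+G^2+1$, after adding the constant $G^2+1$. Problems of this kind occur in variance-optimal hedging [25] and, once the dynamics are penalized, in linear-quadratic control with random coefficients [4, 28].

If only the linear terms are random, certainty equivalence reduces (1) to a deterministic problem. If the quadratic terms are random, that reduction fails, and dynamic programming nests $T$ nonlinear conditional expectations. Shapiro and Nemirovski [27] argued that multistage programs are generically intractable, because the scenario trees needed by sampling methods grow exponentially with $T$. To our knowledge, two questions have remained open even for (1).

1. Is the exponential growth necessary, and if not, is there a polynomial algorithm?
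2. Can a quantum computer gain more than the quadratic factor known for Monte Carlo estimation [20] and nested expectations [5, 29]?

The second question matters because error correction may consume a quadratic gain [2].

### 1.1 Our contributions

We answer both questions. Table 1 compares the bounds.

- **A quasi-polynomial classical algorithm.** An $\epsilon$-estimate can be computed at cost $(n\kappa)^{O(\log(n\kappa))}\epsilon^{-O(1)}$. The algorithm only samples continuations of histories it has already generated.
- **A matching lower bound.** Every classical algorithm needs $\min\{T,\kappa\}^{\Omega(\log\kappa)}$ queries when $T\ge\log^6\kappa$. For $\kappa=T^{\Theta(1)}$, the complexity is thus $T^{\Theta(\log T)}$.
- **A superpolynomial quantum speedup.** A quantum algorithm needs only $\tilde O(\sqrt\kappa/\epsilon)$ queries. Up to logarithms, this is the cost of estimating one expectation with values in $[1,\kappa]$. The bound holds for every information pattern. For a pattern with bounded memory, the classical complexity is $2^{\Omega(T)}$.

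The separations are unconditional statements about queries. The classical bounds match only when $\kappa$ and $T$ are polynomially related, and we have not optimized the constants in the exponents.

**Table 1: Scenario complexity.** The first three methods also cover non-quadratic problems.

| Method | Model | Bound |
|---|---|---|
| Dynamic stochastic approximation [19] | classical | $(T/\epsilon)^{O(T)}$, other parameters fixed |
| Online mirror descent [31] | classical | exponential in $T$ or in the iteration count |
| Multilevel Monte Carlo [29] | quantum | $\epsilon^{-1}\log^{O(T)}(1/\epsilon)$, for fixed $T$ |
| Theorem 1 | classical | $(n\kappa)^{O(\log(n\kappa))}\epsilon^{-O(1)}$ |
| Theorem 3 (lower bound) | classical | $\min\{T,\kappa\}^{\Omega(\log\kappa)}$ |
| Theorem 2 | quantum | $\tilde\Theta(\sqrt\kappa/\epsilon)$ |

### 1.2 Related work

**Multistage stochastic programming.** Lan and Shapiro [18] survey the area. Cutting-plane methods handle long horizons under stagewise independence, and [22] treats Markovian data. For general dependence, the bounds of [19, 27] are exponential in $T$. Zhang and Jaillet [31] evaluate first-order iterates recursively at a cost exponential in the number of iterations. With acceleration, that number is still of order $\sqrt\kappa$. Shin, Na and Anitescu [28] study linear-quadratic problems with dependent multiplicative noise and show that a truncated lookahead is nearly optimal. Their subproblems grow exponentially with the lookahead.

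**Quantum algorithms.** The speedups for nested expectations [5, 29] and optimal stopping [9] are at most quadratic. For deterministic linear-quadratic control with a large, succinctly described state, there are quantum algorithms [14] and BQP-completeness results [26]. In (1) the decisions are short vectors, and the difficulty comes from the scenario tree.

Our quantum algorithm rests on the observation that Hadamard gates diagonalize the nonanticipativity projection of Rockafellar and Wets [23]. Given this, linear-system solvers [7, 12] also yield a polynomial algorithm. We give a direct circuit, which runs the Cayley-transform iteration of Eyre and Milton [10] in the manner of a transducer [3].

**Tree evaluation.** The value of our hard instance is the conductance of a series-parallel network, a quantity studied through span programs in [15, 16]. The closest lower bound is that of Zhan, Kimmel and Hassidim [30], which Jeffery and Kimmel [16] related to effective resistance. For NAND trees of depth $T$ with $k$ faults, it gains a factor of about $\log(T/k)$ per fault. This gives $T^{\Omega(\log\log T)}$ at $k\asymp\log T$. Our construction gains a power of $T$ per layer. We compose the layers by a simulation of the kind used in query composition theorems [11].

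**Other ingredients.** Quadratic convergence of policy iteration is due to Kleinman [17]. Conditional mini-batches with second-order bias in function value are used in [13]. Our rollouts carry Rosenbluth weights [24]. Extrapolation of analytic functions from noisy values is studied in [8].

**Notations.** $\|\cdot\|$ is the Euclidean or spectral norm, $\log$ has base 2, and $\tilde O$ hides logarithms of $\kappa/\epsilon$. The *cost* of a classical procedure is its worst-case number of queries, random draws and real arithmetic operations. We set
$$N:=10n^4\kappa.$$

## 2 Rollout, Extrapolation and Quantum Methods

A *node* of depth $t$ is a history $u=(\xi_1,\dots,\xi_t)$, and $u\zeta$ is its child with next seed $\zeta$. Let $z^\top P_uz$ be the optimal expected cost given $u$ and $(x_0,\dots,x_t)=z$, where we allow any real $x_0$. Dynamic programming gives

$$
P_\xi=Q(\xi),\qquad M_u:=\mathbb E_\zeta P_{u\zeta},\qquad z^\top P_uz=\min_{a\in\mathbb R^d}(z,a)^\top M_u(z,a),\qquad v^*=P_\emptyset. \tag{2}
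$$

All these matrices lie between $I$ and $\kappa I$. The lower bound follows from $Q\succeq I$, and the upper bound from setting the remaining decisions to zero.

**Definition 1.** An *$\eta$-estimator* is a randomized procedure that, given any node $u$ of depth less than $T$, returns a symmetric $\hat M$ with $\|\hat M-M_u\|\le\eta$ with probability at least $3/4$.

The entrywise median of $O(\log(1/\delta))$ runs has error at most $n\eta$ with probability at least $1-\delta$. We call this *amplification*.

The *greedy extension* of $z$ for a positive definite $\hat M$ is the vector $\hat y=(z,a)$ that minimizes $\hat y^\top\hat M\hat y$. Its loss is of second order in the error of $\hat M$.

**Lemma 1.** Let $M\succeq I$ and $\|\hat M-M\|\le\alpha\le1/2$. Let $p=\min_a(z,a)^\top M(z,a)$, and let $\hat y$ be the greedy extension of $z$ for $\hat M$. Then

$$
(1-\alpha)p\le\hat y^\top\hat M\hat y\le(1+\alpha)p,\qquad p\le\hat y^\top M\hat y\le(1+2\alpha^2)p.
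$$

Simulating the greedy policy should therefore improve an estimator. Plain simulation can have very large variance, since rare paths may carry most of the cost. Algorithm 1 avoids this by resampling from a mini-batch at each stage.

> **Algorithm 1: Weighted rollout**
>
> **Input:** a node $u$ of depth $t<T$, a nonzero $y\in\mathbb R^{1+(t+1)d}$, and an estimator. Set $m=\lceil T\kappa\rceil$ and $\omega=1$.
>
> 1. Draw independent seeds $\zeta_1,\dots,\zeta_m$.
> 2. If $u$ has depth $T-1$, return $\frac\omega m\sum_jy^\top Q(u\zeta_j)y$.
> 3. For each $j$, obtain an estimate $\hat M_j$ of $M_{u\zeta_j}$. Let $\hat y_j$ be the greedy extension of $y$ for $\hat M_j$. Put $h_j=\hat y_j^\top\hat M_j\hat y_j$ and $\bar h=\frac1m\sum_jh_j$.
> 4. Draw $J$ with $\mathbb P(J=j)=h_j/(m\bar h)$.
> 5. Set $\omega\leftarrow\omega\bar h/h_J$, $u\leftarrow u\zeta_J$ and $y\leftarrow\hat y_J$. Go to step 1.

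**Lemma 2 (Correction).** There is an absolute constant $C_1$ with the following property. If $\eta\le1/N$, then averaging weighted rollouts turns an $\eta$-estimator of cost $c\ge1$ into an $N\eta^2$-estimator of cost at most $\eta^{-C_1}c$.

Lemma 2 needs an accurate starting point. To obtain one, consider the instances
$$Q_s:=I+(Q-I)/s,\qquad s\ge1.$$
They all satisfy Assumption 1, and $Q_1=Q$. Write $M_u(s)$ for their matrices (2). For large $s$, the identity is an accurate estimate.

Reusing an estimate at a nearby value of $s$ permits only inverse-polynomial steps, and each step multiplies the cost. Extrapolation of logarithmic order lets us reduce $s$ by a constant factor instead. For an integer $L\ge1$ and $j=1,\dots,L$, put

$$
s_j:=s\Big(1+\frac{L+j}{4L}\Big)\in\Big(\frac54s,\frac32s\Big],\qquad \lambda_j:=\prod_{i\le L,\ i\ne j}\frac{L+i}{i-j}.
$$

**Lemma 3 (Extrapolation).** For every $s\ge1$ and every node $u$ of depth less than $T$,

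$$
\Big\|M_u(s)^{-1}-\sum_{j=1}^L\lambda_jM_u(s_j)^{-1}\Big\|\le3^{-L},\qquad\sum_{j=1}^L|\lambda_j|\le8^L.
$$

With $L=O(\log N)$, extrapolation magnifies errors only polynomially. A constant number of corrections pays for this loss.

> **Algorithm 2: The estimator $\mathcal E_s$ for $Q_s$**
>
> **Input:** a node $u$. Set $L=\lceil5\log_3N\rceil$.
>
> 1. If $s\ge\kappa N^2$, return $I$.
> 2. For $j=1,\dots,L$, apply Lemma 2 four times to $\mathcal E_{s_j}$, starting from $\eta=N^{-2}$. Amplify the result to failure probability $1/(4L)$ and run it at $u$ to obtain $\hat M_j$.
> 3. Return $\big(\sum_j\lambda_j\hat M_j^{-1}\big)^{-1}$.

In both algorithms, a run that meets a matrix that should be positive definite but is not returns an arbitrary answer.

**The quantum circuit.** A quantum query is the map $|\xi\rangle|w\rangle\mapsto|\xi\rangle|w\oplus Q(\xi)\rangle$, where entries have $B$ bits. Running the simulator's code reversibly implements it.

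Identify a function $x(\xi)\in\mathbb C^n$ with the vector $2^{-bT/2}\sum_\xi x(\xi)\otimes|\xi\rangle$. These vectors form a space $\mathcal H$ with inner product $\mathbb E[x^\dagger x']$. Let $e$ be the constant function $(1,0,\dots,0)$. Let $\mathcal N$ be the subspace of functions that have $x_0=0$ and obey the information constraints. The feasible policies are the real points of $e+\mathcal N$.

Put $A=Q/\sqrt\kappa$ and $\Gamma=(I-A)(I+A)^{-1}$, acting scenario by scenario. The spectrum of $A$ lies in $[\kappa^{-1/2},\kappa^{1/2}]$, so
$$\|\Gamma\|\le\frac{\sqrt\kappa-1}{\sqrt\kappa+1}\le1-\frac1{\sqrt\kappa}. \tag{3}$$
For a guess $\nu\in[1,\kappa]$ of $v^*$, put $\rho=(\sqrt\kappa-\nu)/(\sqrt\kappa+\nu)$ and $\tau=\sqrt{1-\rho^2}$. Let $R$ act as $\rho$ on $e$, as $+1$ on $\mathcal N$, and as $-1$ on the vectors orthogonal to both.

**Lemma 4.** The unique solution of $\psi=R\Gamma\psi+\tau e$ satisfies
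$$\tau\langle e,\Gamma\psi\rangle-\rho=\gamma(\nu):=\frac{\nu-v^*}{\nu+v^*}.$$

Algorithm 3 runs this fixed-point iteration in the amplitudes. It acts on $\mathbb C^{2\ell}\oplus(\mathcal H\otimes(\mathbb C^2)^{\otimes2\ell})$. The first summand has orthonormal basis $f_1,\dots,f_{2\ell}$, and we write $\bar e=e\otimes|0\rangle$.

> **Algorithm 3: Quantum fixed-point iteration**
>
> Start from $(2\ell)^{-1/2}\sum_jf_j$. For $j=1,\dots,2\ell$:
>
> 1. On the second summand, apply $U=\begin{pmatrix}\Gamma&\sqrt{I-\Gamma^2}\\\sqrt{I-\Gamma^2}&-\Gamma\end{pmatrix}$ to $\mathcal H$ and the $j$-th ancilla qubit.
> 2. Map $\bar e\mapsto\rho\bar e+\tau f_j$ and $f_j\mapsto\tau\bar e-\rho f_j$. Act as $R$ on $e^\perp\otimes|0\rangle$, and as the identity on the remaining orthogonal complement.

## 3 Complexity Analysis

All proofs are in the appendix. Throughout, $0<\epsilon\le1/2$.

**Classical complexity.** The recursion in Algorithm 2 has depth $O(\log N)$, and each level multiplies the cost by $N^{O(1)}$.

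**Theorem 1.** Under Assumption 1, a classical algorithm computes an $\epsilon$-estimate at cost
$$(n\kappa)^{O(\log(n\kappa))}\,\epsilon^{-O(1)}.$$
The implied constants are absolute.

**Quantum complexity.** The next bound does not depend on the order in which information arrives.

**Theorem 2.** Under Assumption 1, a quantum algorithm computes an $\epsilon$-estimate with
$$O\Big(\frac{\sqrt\kappa}{\epsilon}\log\frac\kappa\epsilon+\sqrt\kappa\log^3\kappa\Big)$$
queries and $\mathrm{poly}(n,b,B,\kappa,1/\epsilon)$ gates. The same holds if each $x_t$ may depend on an arbitrary prescribed subset of the seeds.

This query bound is optimal up to logarithms. Take $Q=WI$ with $W(\xi)\in\{1,\kappa\}$, so that $v^*=\mathbb EW$. For small $\epsilon$, an $\epsilon$-estimate distinguishes two values of $\mathbb P(W=\kappa)$ that are of order $1/\kappa$ and differ by $\Theta(\epsilon/\kappa)$. When there are enough scenarios, this requires $\Omega(\sqrt\kappa/\epsilon)$ queries by the approximate counting bound of Nayak and Wu [21].

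**Computing decisions.** Both algorithms also produce policies.

**Corollary 1.** There is a randomized online policy for (1) with expected objective at most $(1+\epsilon)v^*$ whose decisions are computed within the cost bound of Theorem 1. There is also such a policy computed in quantum polynomial time.

**Remark.** Linear dynamics are constraints of the form $C(\xi)x=0$. Suppose the constrained optimum minimizes $\mathbb E[x^\top Qx+2\mu^\top Cx]$ for a multiplier $\mu(\xi)$. Since $\Lambda\|Cx\|^2\ge2\mu^\top Cx-\|\mu\|^2/\Lambda$, the unconstrained instance $Q+\Lambda C^\top C$ has value within $\mathbb E\|\mu\|^2/\Lambda$ of the constrained value. The value estimates therefore extend to such problems when $\|C\|$ and $\mathbb E\|\mu\|^2$ are polynomially bounded.

## 4 Lower Bounds for Multistage Stochastic Quadratic Programming

The following bounds apply to all randomized algorithms. Queries may be adaptive, and computation between queries is free.

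**Theorem 3.** There are absolute constants $c,\kappa_0>0$ such that, for $\kappa\ge\kappa_0$ and $T\ge\log^6\kappa$, every classical algorithm that computes a $\frac12$-estimate under Assumption 1 makes at least
$$\min\{T,\kappa\}^{c\log\kappa}$$
queries in the worst case. This holds already for $b=d=1$.

The hard instance is a weighted hedging problem in which only every second shock can be traded. Its value alternates arithmetic and harmonic means along the tree. It is small if the traded shocks drive the weight and large if the untraded shocks do. Deciding which shocks are responsible takes polynomially many samples, and we nest this question $\Theta(\log\kappa)$ times.

Theorems 1–3 together answer the two questions of the introduction.

**Corollary 2.** Let $\kappa=T^{\Theta(1)}$, and let $d$ and $1/\epsilon$ be at most polynomial in $T$. The classical query complexity of MSQP is $T^{\Theta(\log T)}$, while the quantum query complexity is polynomial in $T$.

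In particular, the speedup for (1) is exactly quasi-polynomial in this regime. Theorem 1 relies on the decision maker remembering the whole past, and the next result shows that this is necessary.

**Theorem 4.** Let $T=2h$, $b=1$ and $d=2$, and allow $x_t$ to depend only on the last $h-1$ seeds $\xi_{t-h+1},\dots,\xi_{t-1}$. For a suitable $\kappa=O(T^2)$, a $\frac14$-estimate requires $\Omega(2^{T/4}/T)$ classical queries, while $\tilde O(T)$ quantum queries suffice.

## Broader Impact

These results concern worst-case complexity. They identify a class of planning problems in which a fault-tolerant quantum computer has a superpolynomial query advantage, but they make no prediction about instances of practical size.

# Appendix

## A Proofs of Lemmas 1–3

### A.1 Proof of Lemma 1

Since $M\succeq I$, we have $(1-\alpha)M\preceq\hat M\preceq(1+\alpha)M$. Minimizing over $a$ gives the first claim.

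Let $y$ be the greedy extension of $z$ for $M$. Put $\Delta=\hat y-y$ and $\|w\|_M^2=w^\top Mw$. The vector $\Delta$ is supported on the last block, so optimality gives $\Delta^\top My=0$ and $\Delta^\top\hat M\hat y=0$. Hence
$$\|\Delta\|_M^2=\Delta^\top(M-\hat M)\hat y\le\alpha\|\Delta\|_M\|\hat y\|_M.$$
It follows that $\|\hat y\|_M^2=p+\|\Delta\|_M^2\le p+\alpha^2\|\hat y\|_M^2$. The second claim follows from $(1-\alpha^2)^{-1}\le1+2\alpha^2$. $\square$

### A.2 Proof of Lemma 2

Put $\alpha=n\eta$, so that $\alpha\le1/(8T)$. Assume first that every estimate used in step 3 of Algorithm 1 has error at most $\alpha$.

**One iteration.** Condition on the past at the start of an iteration, and let $Y=\omega\,y^\top M_uy$. Let $Y'$ be the same quantity at the start of the next iteration, or the output if the rollout stops.

The numbers $p_j=y^\top P_{u\zeta_j}y$ are i.i.d. with mean $\mu=y^\top M_uy$, and $0<p_j\le\kappa\|y\|^2\le\kappa\mu$. Their average $\bar p$ therefore satisfies
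$$\mathbb E\bar p=\mu,\qquad\mathbb E\bar p^2\le(1+\kappa/m)\mu^2\le(1+1/T)\mu^2. \tag{4}$$

If the rollout stops, then $Y'=\omega\bar p$. Otherwise put $g_j=\hat y_j^\top M_{u\zeta_j}\hat y_j$, so that $Y'=\omega\bar hg_J/h_J$. Averaging over $J$ and using Lemma 1 gives
$$\mathbb E_JY'=\frac\omega m\sum_jg_j\in\big[\omega\bar p,\ (1+2\alpha^2)\omega\bar p\big].$$
Lemma 1 also gives the pointwise bound
$$0\le Y'\le\frac{(1+\alpha)(1+2\alpha^2)}{1-\alpha}\,\omega\bar p\le e^{4\alpha}\omega\bar p.$$
In both cases, (4) yields
$$Y\le\mathbb EY'\le(1+2\alpha^2)Y,\qquad\mathbb EY'^2\le e^{8\alpha}(1+1/T)Y^2.$$

**One rollout.** There are at most $T$ iterations. If $Y_0=y^\top M_uy$ for the input $(u,y)$, then the output $Z$ satisfies
$$Y_0\le\mathbb EZ\le(1+4T\alpha^2)Y_0,\qquad\mathbb EZ^2\le e^2Y_0^2.$$

**Recovering the matrix.** For each $y$ that is a standard basis vector or a sum of two distinct ones, average $\lceil60n^2\alpha^{-4}\rceil$ independent rollouts. There are at most $n^2$ such vectors. By Chebyshev's inequality, with probability at least $7/8$ every average is within $\alpha^2Y_0$ of its mean, and hence within $5T\alpha^2Y_0$ of $Y_0$.

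Since $Y_0\le\kappa\|y\|^2$, polarization recovers every entry of $M_u$ within $10T\kappa\alpha^2$. The spectral error is at most $10nT\kappa\alpha^2\le N\eta^2$.

**Failures and cost.** The construction uses $\eta^{-O(1)}$ estimates and $\eta^{-O(1)}$ further operations, because $n,T,\kappa\le1/\eta$. Amplify each estimate to accuracy $\alpha$ so that the failure probabilities sum to at most $1/8$.

Couple the run with an ideal run in which each inaccurate estimate is replaced by the exact matrix. The analysis above applies to the ideal run, and the two runs agree with probability at least $7/8$. The success probability is thus at least $3/4$, and the cost is $\eta^{-O(1)}c$. $\square$

### A.3 Proof of Lemma 3

Let $u$ have depth $t$. Consider the space of real functions $x$ on the scenarios through $u$ such that $(x_0,\dots,x_{t+1})$ is constant and the later decisions are nonanticipative. Give it the inner product $\mathbb E[x^\top x'\mid u]$.

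Let $D\succeq0$ be the operator of the quadratic form $\mathbb E[x^\top(Q-I)x\mid u]$ on this space. Let $V$ be the isometry $y\mapsto(y,0)$, so that $V^*x=(x_0,\dots,x_{t+1})$. By definition,
$$y^\top M_u(s)y=\min\{\langle x,(I+D/s)x\rangle:V^*x=y\}.$$
Solving this linearly constrained problem gives
$$M_u(s)^{-1}=V^*(I+D/s)^{-1}V.$$
By the spectral theorem, it suffices to prove the error bound for the scalar functions $s\mapsto1-a/(a+s)$ with $a\ge0$.

The $\lambda_j$ are the Lagrange weights for evaluation at $s$ from the points $s_j$. In particular, they sum to 1. Let $\pi$ be the polynomial of degree less than $L$ that interpolates $1/(a+\cdot)$ at these points. The polynomial $1-(a+s')\pi(s')$ vanishes at every $s_j$ and equals 1 at $s'=-a$. It therefore equals $\prod_j(s_j-s')/(s_j+a)$. The extrapolation error is
$$\frac a{a+s}\prod_{j=1}^L\frac{s_j-s}{s_j+a}\le3^{-L}.$$

Finally,
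$$|\lambda_j|\le\frac{(2L)!}{(L+1)!\,(j-1)!\,(L-j)!}=\binom{2L}{L-1}\binom{L-1}{j-1}.$$
Summing over $j$ gives at most $4^L2^L$. $\square$

## B Complexity Analysis

### B.1 The classical algorithm: proof of Theorem 1

Starting from an $N^{-2}$-estimator, $i$ applications of Lemma 2 give accuracy $N^{-1-2^i}$. They multiply the cost by at most
$$\prod_{j<i}N^{C_1(1+2^j)}\le N^{2C_12^i}. \tag{5}$$
We also use the elementary bound
$$X\succeq\mu I,\quad\|\hat X-X\|\le\beta\le\mu/2\quad\Longrightarrow\quad\|\hat X^{-1}-X^{-1}\|\le2\beta/\mu^2. \tag{6}$$

We show by induction on the recursion that $\mathcal E_s$ is an $N^{-2}$-estimator for $Q_s$. If $s\ge\kappa N^2$, then $I\preceq Q_s\preceq(1+N^{-2})I$. The same bounds hold for $M_u(s)$, which settles the base case.

Otherwise, four corrections give accuracy $N^{-17}$. With probability at least $3/4$, every $\hat M_j$ in step 2 is then within $nN^{-17}$ of $M_u(s_j)$. The choice of $L$ gives $3^{-L}\le N^{-5}$ and $8^L\le9N^{10}$. By Lemma 3 and (6),
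$$\Big\|\sum_j\lambda_j\hat M_j^{-1}-M_u(s)^{-1}\Big\|\le N^{-5}+18nN^{-7}\le2N^{-5}.$$
Since $M_u(s)^{-1}\succeq I/\kappa$, a second use of (6) bounds the output error by $4\kappa^2N^{-5}\le N^{-2}$. This completes the induction.

By (5), the cost of $\mathcal E_s$ is at most $N^{O(1)}$ times the largest cost of the $\mathcal E_{s_j}$. As $s_j>5s/4$, the recursion from $s=1$ has depth $O(\log N)$. Hence $\mathcal E_1$ costs $N^{O(\log N)}$.

Apply Lemma 2 to $\mathcal E_1$ until the accuracy first reaches $\epsilon$. By (5), this multiplies the cost by $(N/\epsilon)^{O(1)}$. Run the resulting estimator at the root and output $\min_a(1,a)^\top\hat M(1,a)$. By Lemma 1 and (2), this is an $\epsilon$-estimate. $\square$

### B.2 The quantum algorithm: proofs of Lemma 4 and Theorem 2

**Proof of Lemma 4.** The solution is unique because $\|R\Gamma\|<1$. Let $x=e+y$ be the optimal policy, with $y\in\mathcal N$, and put $v=v^*/\sqrt\kappa$.

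Optimality means $Ax\perp\mathcal N$. Thus $\langle e,Ax\rangle=\langle x,Ax\rangle=v$, and $Ax=ve+w$ with $w$ orthogonal to $e$ and $\mathcal N$. For $\chi=(I+A)x$ we obtain
$$\chi=(1+v)e+y+w,\qquad\Gamma\chi=(1-v)e+y-w,\qquad R\Gamma\chi=\rho(1-v)e+y+w.$$
So $\chi-R\Gamma\chi=\beta e$, where $\beta=(1-\rho)+(1+\rho)v>0$. Hence $\psi=\tau\chi/\beta$, and
$$\tau\langle e,\Gamma\psi\rangle-\rho=\frac{(1-\rho^2)(1-v)-\rho\beta}{\beta}=\frac{(1-\rho)-(1+\rho)v}{(1-\rho)+(1+\rho)v}.$$
Substituting $(1-\rho)/(1+\rho)=\nu/\sqrt\kappa$ proves the claim. $\square$

**Proof of Theorem 2.**

*Implementation.* To apply $U$, query $Q(\xi)$, compute and apply the corresponding orthogonal matrix of order $2n$, and uncompute. This takes two queries and polynomially many gates, to any inverse-polynomial precision.

For step 2, apply a Hadamard gate to every seed qubit. A function does not depend on $\xi_t$ exactly when its transform is supported on the value 0 in the $t$-th seed register. In the new basis, $e$ is therefore the all-zero basis vector. The space $\mathcal N$ is spanned by the basis vectors that name a coordinate other than $x_0$ and have 0 in every seed register that this coordinate may not see.

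Step 2 thus consists of a computable sign and a two-dimensional orthogonal map. It needs no queries. Neither this argument nor Lemma 4 requires the information sets to be nested.

*The amplitudes.* Let $\psi_j/\sqrt{2\ell}$ be the component in $\mathcal H\otimes|0\rangle$ after iteration $j$. Each ancilla is acted on by $U$ only once, so components with a nonzero ancilla never return to this subspace. Consequently,
$$\psi_0=0,\qquad\psi_j=R\Gamma\psi_{j-1}+\tau e.$$
The final amplitude of $f_j$ is $(\tau\langle e,\Gamma\psi_{j-1}\rangle-\rho)/\sqrt{2\ell}$.

By (3), $\|\psi\|\le\sqrt\kappa$ and $\|\psi_j-\psi\|\le\sqrt\kappa\exp(-j/\sqrt\kappa)$. Take $\ell=\lceil\sqrt\kappa\ln(2\sqrt\kappa/\delta)\rceil$. By Lemma 4, the overlap of the final state with $\ell^{-1/2}\sum_{j>\ell}f_j$, multiplied by $\sqrt2$, is within $\delta/2$ of $\gamma(\nu)$.

The Hadamard test with amplitude estimation [6] estimates the real part of such an overlap within $\delta/4$, with failure probability $p$, from $O(\delta^{-1}\log(1/p))$ controlled runs of the circuit and its inverse. We therefore obtain $\gamma(\nu)$ within $\delta$ using
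$$O\big(\sqrt\kappa\,\delta^{-1}\log(\kappa/\delta)\log(1/p)\big) \tag{7}$$
queries.

*Choosing the guess.* Some power of two $\nu\in[1,\kappa]$ has $1\le v^*/\nu\le2$, and hence $|\gamma(\nu)|\le1/3$. Estimate $\gamma$ within $1/12$ at all powers of two in this range, with total failure probability at most $1/10$. Choose a $\nu$ whose estimate has absolute value at most $5/12$. Then $|\gamma(\nu)|\le1/2$.

Compute a new estimate $\hat\gamma$ of $\gamma(\nu)$ within $\epsilon/12$, with failure probability at most $1/10$. Output $\hat v=\nu(1-\hat\gamma)/(1+\hat\gamma)$. The function $\ln\frac{1-\gamma}{1+\gamma}$ is 4-Lipschitz on $[-7/12,7/12]$, so $|\ln(\hat v/v^*)|\le\epsilon/3$. Summing (7) gives the query bound. $\square$

### B.3 Proof of Corollary 1

Section B.1 provides classical estimators of any accuracy. For the quantum case, note that $y^\top M_uy/\|y\|^2$ is the value of an instance covered by Theorem 2. It is obtained by restricting $Q$ to the span of $y/\|y\|$ and the later coordinates. Polarization then gives a quantum estimator in polynomial time.

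At each visited node, estimate $M_u$ within $\alpha$ with failure probability $\delta$. Replace the estimate by $I$ if its spectrum leaves $[1/2,2\kappa]$, and play the greedy extension $\hat y$ of the past decisions $z$. Even after a failure,
$$\hat y^\top M_u\hat y\le2\kappa\,\hat y^\top\hat M\hat y\le4\kappa^2\|z\|^2\le4\kappa^2z^\top P_uz.$$
By Lemma 1, each stage multiplies the expected optimal continuation cost by at most $1+2\alpha^2+4\kappa^2\delta$. Choosing $\alpha^2=\kappa^2\delta=\epsilon/(12T)$ bounds the total factor by $1+\epsilon$. $\square$

## C Lower Bounds

### C.1 Proof of Theorem 3

**The instances.** Write the seeds as $\xi_t\in\{\pm1\}$. Fix integers $k,r\ge1$, use the horizon $2rk$, and put
$$K=2^{20k},\qquad\theta=\frac{2\ln K}{\sqrt r},\qquad\phi(s)=\frac1{1+\exp(-\theta s)}.$$
Define $a(\xi)$ by $a_0=1$, $a_t=\xi_t$ for even $t\ge2$, and $a_t=0$ for odd $t$. For a weight $W(\xi)\in\{1,K\}$, let
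$$Q=I+(W-1)aa^\top,\qquad\text{so that}\qquad I\preceq Q\preceq2rkK\,I.$$

The terms $x_t\xi_t$ are martingale differences, so $\mathbb E(a^\top x)^2=1+\sum_{t\text{ even}}\mathbb Ex_t^2$, with sums taken over $t\ge1$. The objective therefore equals
$$\mathbb E\Big[W\Big(1+\sum_{t\text{ even}}x_t\xi_t\Big)^2\Big]+\sum_{t\text{ odd}}\mathbb Ex_t^2.$$
It is optimal to set the odd decisions to zero. In the remaining problem, the optimal cost from node $u$ with current wealth $w$ has the form $V_uw^2$, because
$$\min_x\tfrac12\big[V_+(w+x)^2+V_-(w-x)^2\big]=\frac{2V_+V_-}{V_++V_-}\,w^2.$$
Thus $V=W$ at the leaves. The value $V_u$ is the arithmetic mean of its children's values if the next step is odd, and their harmonic mean if it is even. All values lie in $[1,K]$, and $v^*=V_\emptyset$.

**The two distributions.** Cut the tree into $k$ layers of *blocks*, each of depth $2r$. The bottom nodes of a block are its *exits*, indexed by $z\in\{\pm1\}^{2r}$. They are the roots of the blocks in the next layer.

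The root of the tree receives a label $+1$ or $-1$, which is the hypothesis to be tested. Given the label $c$ of its root, each block labels its exits as follows, independently of the other blocks. It draws an independent uniform sign $\sigma_u$ for each internal node and sets
$$S_+(z)=\sum_{t\text{ odd}}\sigma_{z_{<t}}z_t,\qquad S_-(z)=\sum_{t\text{ even}}\sigma_{z_{<t}}z_t.$$
Given the signs, each exit $z$ independently receives label $y\in\{\pm1\}$ with probability $\phi(yS_c(z))$. A leaf has weight $K$ if its label is $+1$, and weight 1 otherwise. A query reveals only the label of one leaf.

**Lemma 5 (Gap).** A labelled node with $i$ layers below it satisfies
$$\mathbb E[V\mid\text{label}=-1]\le32^i,\qquad\mathbb E[K/V\mid\text{label}=+1]\le32^i.$$

*Proof.* The case $i=0$ is immediate. Let $i\ge1$, let the label be $-1$, and condition on the signs of the block below the node. By induction, exit $z$ has expected value at most $g(S_-(z))$, where $g(s)=32^{i-1}+K\phi(s)$.

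Both means are increasing and concave, so the root value is an increasing concave function of the exit values. By Jensen's inequality, its expectation is at most the value computed from the numbers $g(S_-(z))$.

In that computation, the value at a node depends only on its depth and on the partial sum of $S_-$. At an odd step, the two children have equal values. At an even step, the partial sum moves by $\pm1$ and the reciprocals are averaged. The result is therefore $1/\mathbb E[1/g(S)]$, where $S$ is a sum of $r$ independent uniform signs.

Since $\mathbb ES^4\le3r^2$, the Paley–Zygmund inequality and symmetry give $\mathbb P(S\le-\sqrt r/2)\ge3/32>1/16$. On this event, $K\phi(S)\le1$. Hence
$$1/\mathbb E[1/g(S)]\le16(32^{i-1}+1)\le32^i.$$

The quantities $K/V$ obey the same recursion with the two means exchanged. The same argument, with $-S_+$ in place of $S_-$, gives the second bound. $\square$

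**Lemma 6 (Few exits reveal little).** Fix $q$ distinct exits $z^1,\dots,z^q$ of a block and labels $y_1,\dots,y_q$. The probabilities of these labels under $c=+1$ and under $c=-1$ differ by a factor of at most $\exp(2\theta q^2)$.

*Proof.* The probability under $c$ is $\mathbb E\prod_i\phi(y_iS_c(z^i))$. Group steps $2j-1$ and $2j$ into round $j$. The vector $(S_c(z^i))_{i\le q}$ is a sum of $r$ independent vectors in $\{\pm1\}^q$, one for each round.

Partition the chosen exits by their prefixes of length $t$. These partitions become finer as $t$ grows, so they change in at most $q-1$ rounds. In every other round, the increment vector has the same law for both values of $c$. It is constant on each class, with independent uniform signs on different classes.

We can therefore couple the two sums so that $|S_+(z^i)-S_-(z^i)|\le2q$ for all $i$. The claim follows because $\ln\phi$ is $\theta$-Lipschitz. $\square$

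**Lemma 7 (Removing a layer).** Suppose $4\theta^{1/3}\le1$, and fix the root labels of all blocks in one layer. An algorithm that makes $q$ queries in expectation to their exit labels can be simulated exactly with at most $5\theta^{1/3}q$ expected queries to the root labels. The simulator does not depend on these labels.

*Proof.* Put $q_0=\lfloor\theta^{-1/3}\rfloor$ and $\delta=4\theta^{1/3}$. Repeated queries are answered from memory. For a new exit of a block, let $p_c$ be the law of its label given root label $c$ and the earlier answers in that block.

For the first $q_0$ new queries to a block, apply Lemma 6 to the numerator and the denominator of this conditional probability. This gives
$$p_+\ge\exp(-4\theta q_0^2)\,p_-\ge(1-\delta)p_-.$$
For both values of $c$, we can thus write $p_c=(1-\delta)p_-+\delta p'_c$ with a probability distribution $p'_c$.

The simulator answers a new query as follows.

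- If it has already read the root label $c$ of the block, it samples from $p_c$.
- Otherwise, if this is one of the first $q_0$ queries to the block, it tosses a coin with heads probability $\delta$. On tails it samples from $p_-$. On heads it reads $c$ and samples from $p'_c$.
- Otherwise, it reads $c$ and samples from $p_c$.

Given the entire past, every answer has law $p_c$, so the simulation is exact. The expected number of heads is at most $\delta q$. The third case occurs at most once per block, and only at its query number $q_0+1$. Its expected count is at most $q/(q_0+1)\le\theta^{1/3}q$. $\square$

**Conclusion.** By Lemma 5 and Markov's inequality, with probability at least $9/10$ we have $v^*\le10K^{1/4}$ under hypothesis $-1$. Likewise, with probability at least $9/10$ we have $v^*\ge K^{3/4}/10$ under hypothesis $+1$. Since $K^{1/4}\ge32$, a $\frac12$-estimate exceeds $\sqrt K$ with probability at most $2/5$ in the first case and at least $3/5$ in the second.

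Suppose the algorithm makes at most $q$ queries. Apply Lemma 7 to the $k$ layers from the bottom up. The resulting algorithm has the same output law and reads the hypothesis with probability at most $(5\theta^{1/3})^kq$. Until it does so, its behavior is independent of the hypothesis. Therefore
$$q\ge\tfrac15\,(5\theta^{1/3})^{-k}. \tag{8}$$

It remains to choose the parameters. Take
$$k=\Big\lfloor\frac{\log\kappa}{40}\Big\rfloor,\qquad T'=\min\{T,\sqrt\kappa\},\qquad r=\Big\lfloor\frac{T'}{2k}\Big\rfloor.$$
Then $2rk\le T$ and $2rkK\le\kappa$. Pad the instance to $T$ stages with decisions of cost $x_t^2$.

For large $\kappa_0$ we have $T'\ge\log^6\kappa$. Hence $k\le T'^{1/6}/40$ and $r\ge T'/(4k)$, which give
$$\theta\le56k^{3/2}T'^{-1/2}\le T'^{-1/4}.$$
Enlarging $\kappa_0$ if necessary, $5\theta^{1/3}\le T'^{-1/24}$, so the hypothesis of Lemma 7 holds. Now (8) yields $q\ge\frac15T'^{k/24}$. Since $T'\ge\min\{T,\kappa\}^{1/2}$, the theorem follows. $\square$

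### C.2 Proof of Theorem 4

For $f,g:\{0,1\}^h\to\{\pm1\}$, let
$$\Phi=2^{-3h/2}\sum_{p,q}f(p)(-1)^{p\cdot q}g(q).$$
Aaronson and Ambainis [1] proved that distinguishing $\Phi\ge3/5$ from $|\Phi|\le1/100$ with bounded error takes $\Omega(2^{h/2}/h)$ classical queries to $f$ and $g$.

Use seeds in $\{0,1\}$, and index the two coordinates of each decision by 0 and 1. Let $H$ be the orthogonal $2\times2$ Hadamard matrix. For $t=1,\dots,h$, the decision $x_{t+h}$ depends on $\xi_{t+1},\dots,\xi_{t+h-1}$. Define
$$F_t=x_{t+h}[\xi_t],\qquad G_t=(Hx_{t+h})[\xi_{t+h}].$$
Also put $G_0=x_0f(\xi_1,\dots,\xi_h)$ and $F_{h+1}=x_0g(\xi_{h+1},\dots,\xi_{2h})$. The cost is
$$x^\top Qx=\|x\|^2+10(h+1)^2D,\qquad D=\sum_{t=0}^h(F_{t+1}-G_t)^2.$$
Since $D\le4\|x\|^2$, Assumption 1 holds with $\kappa=1+40(h+1)^2$. One query to $Q$ takes one query to each of $f$ and $g$.

As $x_{t+h}$ varies, $F_t$ ranges over all functions of $(\xi_t,\dots,\xi_{t+h-1})$. Moreover,
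$$G_t=2^{-1/2}\sum_{\xi_t}(-1)^{\xi_t\xi_{t+h}}F_t.$$
The map $F_t\mapsto G_t$ is a bijective $L^2$ isometry, and the composition of these $h$ maps is $H^{\otimes h}$.

Transport each term of $D$ through the remaining isometries. Then $\mathbb ED$ becomes the sum of the squared step lengths of an arbitrary path with $h+1$ steps from $H^{\otimes h}f$ to $g$. Both endpoints are unit vectors, and their inner product is $\Phi$. The minimum is $2(1-\Phi)/(h+1)$, attained by linear interpolation.

For this minimizer, $\mathbb E\|x_{t+h}\|^2=2\mathbb EF_t^2\le2$. Setting $x_1,\dots,x_h$ to zero gives $\mathbb E\|x\|^2\le2(h+1)$. Consequently,
$$1-\Phi\le\frac{v^*}{20(h+1)}\le1.1-\Phi.$$
The normalized value is at most $0.5$ in one case and at least $0.99$ in the other. A $\frac14$-estimate distinguishes them.

Rounding the entries of $Q$ to $O(\log T)$ bits and adding $I/T$ preserves $Q\succeq I$. It changes $v^*$ by a factor $1+O(1/T)$, so the gap persists for large $T$. This proves the classical bound. The quantum bound is Theorem 2. $\square$
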